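\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fock}{\mathfrak{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\Delta_{\eps,\X_n}}
\newcommand{\Deg}{d_{\eps,\X_n}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\gX}{\mathsf{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{sp}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
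\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Quantum unique ergodicity on random data clouds]
{Quantum unique ergodicity of graph Laplacians on random data clouds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Laplacian of an $\eps$-graph on $n$ uniform samples from a closed $m$-dimensional manifold, at eigenvalues of order $\eps^{-2}$. These make up most of the spectrum that the graph resolves. We show that the eigenvectors undergo a transition at $n\eps^{m+1}=1$. On denser graphs they are accurate quasimodes of the Laplace--Beltrami operator, and there are surfaces on which none of them equidistributes. On sparser graphs, in a polynomial range of bandwidths, with high probability \emph{every} such eigenvector equidistributes in phase space, on \emph{every} manifold. In this range the eigenvectors also satisfy $L^\infty$ and Lipschitz bounds that are better by a power than H\"ormander's sharp bounds for eigenfunctions. The proof writes the eigenvalue problem as a Helmholtz equation that is linear in the sampling noise, compares it in operator norm with a model from free probability, and derives a stationary Boltzmann equation in that model.
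\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the high-frequency eigenvectors of graph Laplacians built from random data. Let $\X_n=\{x_1,\dots,x_n\}$ be independent samples from a closed manifold $\M\subset\R^d$ of dimension $m$. A kernel $\eta$ and a bandwidth $\eps$ determine the operator:
\begin{equation}\label{GL}
\GL f(x_i)=\frac{1}{n\eps^{m+2}}\sum_{j=1}^n\eta\Big(\frac{|x_i-x_j|}{\eps}\Big)\big(f(x_i)-f(x_j)\big),
\end{equation}
whose eigenvectors serve as coordinates and as basis functions in graph-based learning.

The bottom of the spectrum is well understood: a fixed eigenvector converges to an eigenfunction of $\M$. Calder, Garc\'ia Trillos and Lewicka \cite{CGL} showed that this convergence is uniform when $n\eps^{m+4}\gg\log n$. They also proved that a normalized eigenvector with eigenvalue $\lambda\le c/\eps$ is bounded, and Lipschitz above the scale $\eps$, with constants $C(\lambda+1)^{m+1}$. The graph, however, resolves much higher frequencies. For a small constant $E$ there are of order $\eps^{-m}$ eigenvalues below $E\eps^{-2}$, and most of them are comparable to $\eps^{-2}$. How large and how regular are the corresponding eigenvectors? Where do they live, and do they still reflect the geometry of $\M$?

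We find that the answers depend on the size of:
\[
\kappa\doteq n\eps^{m+1}.
\]
Heuristically, $\kappa$ is a mean free path: a wave of wavelength $\eps$ follows a geodesic for a distance $\kappa$ before the fluctuations of the sample scatter it. Write the typical degree as $n\eps^m=\eps^{-a}$, so that $\kappa=\eps^{1-a}$. Our main result says that if the samples are uniform and $\frac{40}{41}<a<1$, then on any $\M$ of volume one and dimension $m\ge2$, with very high probability:
\begin{equation}\label{informal}
\frac1n\sum_{i=1}^n g(x_i)f(x_i)^2=\int_\M g+O(\eps^c)
\end{equation}
for a given smooth $g$ and \emph{all} normalized eigenvectors $f$ with $\lambda\asymp\eps^{-2}$ in the band specified in section \ref{sec:setup}. The same holds for observables on phase space. This property is called quantum unique ergodicity. For Laplace--Beltrami eigenfunctions it fails on many manifolds, and in negative curvature it is the conjecture of Rudnick and Sarnak \cite{RS}. Here it requires no assumption on the geodesic flow. The threshold $a=1$ is sharp: for every $a>1$, equidistribution in phase space fails on some surface.

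\subsection{Estimates for eigenvectors}

For $\lambda\asymp\eps^{-2}$ and every $a>0$ we prove:
\[
\|f\|_{L^\infty(\X_n)}+\lambda^{-1/2}\,\mathrm{Lip}(f)\le\lambda^{\frac{m-\gamma}{4}+o(1)},\qquad
\gamma=\begin{cases}21a/20&\text{if }a<1,\\ 1&\text{if }a\ge1.\end{cases}
\]
The exponent $\frac{m-1}{4}$ is that of H\"ormander's bound \cite{Hor68} for eigenfunctions, which zonal harmonics attain on the sphere. When $\frac{20}{21}<a<1$ our exponent is strictly smaller, on every manifold. In this sense random sampling makes eigenvectors more regular than their continuum counterparts need be. For all $a<1$ we also show that every eigenvector is isotropic, as the random wave model of Berry \cite{Berry} predicts.

\subsection{Literature perspective}

Rates of spectral convergence were obtained in \cite{BIK,GGHS,CGT}. More recent works improve the rates or enlarge the range of bandwidths \cite{AV,GLV,BP}. The eigenvector estimates in these papers require a spectral gap, which is not available at our frequencies. Divol \cite{Divol} controls eigenvalues of order smaller than $\eps^{-2}$ under weak assumptions on the data. Heat kernel bounds on geometric graphs, as studied in \cite{GB,RR,GTG}, lead to the exponent $m/4$ in the $L^\infty$ estimate. We know of no earlier equidistribution theorem for the high-frequency eigenvectors of a random geometric graph.

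In other settings, equidistribution is known for most eigenfunctions when the geodesic flow is ergodic \cite{Shn}, and for most eigenvectors of large expanders \cite{ALM,AS}. For Wigner matrices it holds for individual eigenvectors \cite{BY}. Chatterjee and Galkowski obtained it for suitably designed random perturbations of the Dirichlet Laplacian. The operator \eqref{GL} is closer to a weakly disordered Schr\"odinger operator, since its randomness is local. For such operators the Boltzmann limit is due to Spohn \cite{Spohn} and to Erd\H os and Yau \cite{EY}, and diffusion beyond the kinetic scale to Erd\H os, Salmhofer and Yau \cite{ESY}. The closest work known to us is that of Black, Drogin and Hern\'andez \cite{BDH}. They use random matrix methods to go a power beyond the kinetic scale for the Anderson model, and deduce delocalization bounds for most eigenfunctions. From them we take the idea of combining matrix concentration with bounds on spectral projections.

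\subsection{New tools and arguments}

The proof has three ingredients. First, we extend an eigenvector to a smooth function on $\M$. The extension solves a Helmholtz equation whose perturbation is not self-adjoint, but is exactly \emph{linear} in the empirical measure.

Second, the inequalities of Bandeira, Boedihardjo and van Handel \cite{BBvH} and of Brailovskaya and van Handel \cite{BvH} compare such a matrix with an operator on Fock space. They do not apply directly, because the long-wavelength part of the noise makes their covariance parameter of order one. We remove that part and control the rest by a bilinear estimate. The comparison holds in operator norm, which is why it reaches all eigenvectors at once.

Third, in the Fock space model we split an approximate eigenvector into an outgoing and an incoming wave. Each wave is almost fixed by an almost isometry, and this forces it to solve a stationary Boltzmann equation. The splitting is related to the factorization behind Lehner's formula \cite{Lehner} and to the non-backtracking eigenfunctions of \cite{AS}.

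\section{Setup and main results}\label{sec:setup}

We make the following standing assumptions.
\begin{itemize}[leftmargin=2.6em]
\item[(H1)] $\M\subset\R^d$ is a smooth, closed, connected manifold of dimension $m\ge2$ and volume $1$. The points $x_i$ are independent, with law the volume measure $\mu$.
\item[(H2)] The function $z\mapsto\eta(|z|)$ is smooth and nonnegative on $\R^m$, is supported in the unit ball, and has integral $1$.
\item[(H3)] $N\doteq n\eps^m=\eps^{-a}$ for a fixed $a>0$. We put $\kappa\doteq N\eps$.
\end{itemize}
Write $\mu_n=\frac1n\sum_i\delta_{x_i}$ and $\eta_\eps=\eps^{-m}\eta(\cdot/\eps)$, and let $\Delta\le0$ be the Laplace--Beltrami operator. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\M)$. An event holds \emph{with overwhelming probability} if it fails with probability $O(n^{-A})$ for every $A$.

The function $\hat\eta(s)=\int_{\R^m}\eta(|z|)e^{isz_1}\dd z$ has a nondegenerate strict global maximum $\hat\eta(0)=1$, and it vanishes at infinity. Hence there is $E_*\in(0,1)$ such that for $0<E<E_*$ the equation $\hat\eta(k)=1-E$ has exactly one positive root $k=k(E)$, and this root is simple. Fix a compact interval $I\subset(0,E_*)$. We call $f:\X_n\to\R$ an \emph{eigenvector in the band} if:
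\[
\GL f=\lambda f,\qquad \int f^2\dd\mu_n=1,\qquad \eps^2\lambda\in I.
\]
There are of order $\eps^{-m}$ such eigenvalues (Remark \ref{rem:count}). As in \cite{vLBB}, we extend $f$ to $\M$ by:
\begin{equation}\label{ext}
u_f(x)\doteq\frac{\int\eta_\eps(|x-y|)f(y)\dd\mu_n(y)}{\Deg(x)-\eps^2\lambda},
\qquad \Deg(x)\doteq\int\eta_\eps(|x-y|)\dd\mu_n(y).
\end{equation}
The eigenvalue equation says that $u_f=f$ on $\X_n$.

For a symbol $p(x,\xi)$ on $T^*\M$ that is Schwartz in $\xi$, let $\Op(p)$ be the operator with kernel:
\[
(2\pi\eps)^{-m}\int_{T^*_x\M}e^{-i\langle\xi,\exp_x^{-1}y\rangle/\eps}p(x,\xi)\dd\xi,
\]
multiplied by a fixed cutoff that equals $1$ near the diagonal. Fix $\chi_0\in C_c^\infty(0,\infty)$ equal to $1$ near $k(I)$. A function $b$ on the unit cosphere bundle $S^*\M$ is identified with the symbol $b(x,\xi/|\xi|)\chi_0(|\xi|)$. Its average over the fiber at $x$ is $\bar b(x)$, so that $\int_\M\bar b$ is its Liouville average. All test functions $b$ and $g$ are real.

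\subsection{Main results}

\begin{theorem}[Quantum unique ergodicity]\label{thm:QUE}
Let $\frac{40}{41}<a<1$ and $0<c<\min\{1-a,\frac{41a-40}{30}\}$. Let $b\in C^\infty(S^*\M)$ and $g\in C^\infty(\M)$. With overwhelming probability, every eigenvector $f$ in the band satisfies:
\[
\Big|\langle u_f,\Op(b)u_f\rangle-\int_\M\bar b\,\Big|\le\eps^c,\qquad
\Big|\frac1n\sum_{i=1}^n g(x_i)f(x_i)^2-\int_\M g\,\Big|\le\eps^c.
\]
\end{theorem}

By the Borel--Cantelli lemma, almost surely every sequence of eigenvectors in the band equidistributes on $S^*\M$. The next result shows that the condition $a<1$ cannot be relaxed to allow any $a>1$.

\begin{theorem}[Denser graphs]\label{thm:dense}
Let $a>1$ and $0<c<\min\{\frac{a-1}{2},1\}$.
\begin{itemize}[leftmargin=2em]
\item[(i)] Fix $T\in\R$. With overwhelming probability, every eigenvector in the band satisfies, with $k=k(\eps^2\lambda)$:
\[
\big\|e^{iT\sqrt{-\Delta}}u_f-e^{iTk/\eps}u_f\big\|\le\eps^c.
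\]
\item[(ii)] There are a surface $\M\subset\R^3$ and nonzero, nonnegative $b_1,b_2\in C^\infty(S^*\M)$ such that, with overwhelming probability, every eigenvector in the band satisfies:
\[
\min_{j=1,2}|\langle u_f,\Op(b_j)u_f\rangle|\le\eps^c.
\]
\end{itemize}
\end{theorem}

Equidistribution in direction holds on all sparser graphs of polynomial degree.

\begin{theorem}[Isotropy]\label{thm:iso}
Let $0<a<1$, $0<c<\min\{1-a,\frac a{30}\}$ and $b\in C^\infty(S^*\M)$. With overwhelming probability, every eigenvector in the band satisfies:
\[
\Big|\langle u_f,\Op(b)u_f\rangle-\frac1n\sum_{i=1}^n\bar b(x_i)f(x_i)^2\Big|\le\eps^c.
\]
\end{theorem}

\begin{theorem}[Size and Lipschitz regularity]\label{thm:sup}
Let $\gamma=\frac{21a}{20}$ if $a<1$, and $\gamma=1$ if $a\ge1$. Let $\varsigma>0$. With overwhelming probability, every eigenvector in the band satisfies, for all $x,y\in\X_n$:
\[
|f(x)|\le\eps^{-\frac{m-\gamma}{2}-\varsigma},\qquad
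|f(x)-f(y)|\le\eps^{-\frac{m-\gamma}{2}-1-\varsigma}\,d_\M(x,y).
\]
\end{theorem}

\begin{remark}
The constant $\frac{40}{41}$ comes from the method. We expect Theorem \ref{thm:QUE} to hold for all $0<a<1$, but we do not prove this; it would be an analogue of the extended states conjecture for the Anderson model. We also leave open equidistribution at $a=1$, nonconstant densities and discontinuous kernels.
\end{remark}

\subsection{Outline}

Section \ref{sec:kernels} contains deterministic estimates on $\M$, and section \ref{sec:helm} derives the Helmholtz equation. Section \ref{sec:free} introduces the free model and transfers estimates from it to the graph. The model is analyzed in sections \ref{sec:coll} and \ref{sec:waves}. The main theorems are proved in section \ref{sec:proofs}.

\bigskip
\begin{center}{\bf\large PART 1}\end{center}

\section{Functions of the Laplace--Beltrami operator}\label{sec:kernels}

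\subsection{Conventions}

Fix $\tau>0$, as small as needed, and put $\Lambda=\eps^{-\tau}$. We write $U\lesssim V$ or $U=O_*(V)$ if $|U|\le C\Lambda^{C_0}V$ with $C_0$ independent of $\tau$. For operators, $|U|$ means the operator norm. Logarithms of $n$ are $\lesssim1$. A quantity is \emph{negligible} if it is $O(\eps^A)$ for every $A$. All estimates are uniform in $E\in I$, and $k=k(E)$. In formulas for kernels, $d$ stands for $d_\M(x,y)$.

Let $P=\eps\sqrt{-\Delta}$ and $\Pi=\one_{[0,\Lambda]}(P)$. The range $\V$ of $\Pi$ has dimension $\lesssim\eps^{-m}$. Let $\theta(s)=\theta_0(s/\Lambda)$, where $0\le\theta_0\le1$ is smooth and even, equals $1$ on $[0,\frac12]$, and vanishes on $[1,\infty)$. We often write $F$ for the operator $F(P)$. For $\eps\le\gamma\le1$ define:
\[
R_\gamma\doteq\Pi\,\big(|P^2-k^2|+\gamma\big)^{-1}.
\]
H\"ormander's bound \cite{Hor68} reads $\one_{[s,s+\eps]}(P)(x,x)\le C(1+s/\eps)^{m-1}$. Summing it over intervals gives:
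\begin{equation}\label{weyl}
R_\gamma(x,x)\lesssim\eps^{-m},\qquad R_\gamma^2(x,x)\lesssim\gamma^{-1}\eps^{-m},\qquad
\one_{\{|P^2-k^2|\le\gamma\}}(x,x)\lesssim\gamma\eps^{-m}.
\end{equation}
When $a<1$ we have $1/N\ge\eps$, and we use the notation:
\[
R\doteq R_{1/N},\qquad \|v\|_\pm\doteq\|R^{\mp1/2}v\|\quad(v\in\V),\qquad
\chi\doteq\one_{\{|P^2-k^2|\le N^{-1/2}\}}.
\]
Note that $\|v\|^2\le N\|v\|_+^2$.

We need only the basic rules of semiclassical calculus \cite[Chapter 14]{Zworski}. The operator $\Op(p)$ is bounded, and:
\begin{equation}\label{calc}
\begin{gathered}
\Op(p)^*=\Op(\bar p)+O(\eps),\qquad P^2\Op(p)=\Op(|\xi|^2p)+O(\eps),\\
i[P^2,\Op(p)]=\eps\Op(\{|\xi|^2,p\})+O(\eps^2).
\end{gathered}
\end{equation}
Here $\bar p$ is the complex conjugate, and the constants depend on finitely many seminorms of $p$. Also $\Op(g)=g\,\chi_0(P)+O(\eps)$ for $g\in C^\infty(\M)$. For $b\in C^\infty(S^*\M)$, the kernel of $B=\Op(b)$ is $O(\eps^{-m}(1+d/\eps)^{-A})$ for every $A$, and $(1-\theta)B$ and $B(1-\theta)$ have negligible kernels. Finally, a symbol that vanishes on the shell $|\xi|=k$ is divisible by $|\xi|^2-k^2$. Hence, if $a<1$:
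\begin{equation}\label{shell}
\chi\Op(p)=O_*(N^{-1/2})\quad\text{when $p$ vanishes on the shell and has seminorms $\lesssim1$.}
\end{equation}

\subsection{Kernel estimates}

For an even function $F$, let $\check F(|z|)=(2\pi)^{-m}\int_{\R^m}F(|\xi|)e^{i\xi\cdot z}\dd\xi$ and $\mathcal DF(s)=-F'(s)/2s$. We use the Hadamard parametrix for $\cos(t\sqrt{-\Delta})$; see \cite[Section 17.4]{Hor3} or \cite{Sogge}. Integrating it against $\hat F$ gives the following. There are $r_0>0$, an integer $\nu_0$, and smooth functions $\Theta_\nu$ with $\Theta_0=1+O(d^2)$, such that if $F$ is even and Schwartz and $\hat F$ is supported in $[-r/\eps,r/\eps]$ with $r<r_0$, then the kernel of $F(P)$ vanishes for $d>r$, and for $d<r_0$:
\begin{equation}\label{had}
F(P)(x,y)=\eps^{-m}\sum_{\nu=0}^{\nu_0}\eps^{2\nu}\Theta_\nu(x,y)\,(\mathcal D^\nu F)^{\vee}\Big(\frac d\eps\Big)
+O\Big(\int\frac{|F(\eps s)|}{(1+|s|)^{3}}\dd s\Big).
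\end{equation}
Apply this to $K\doteq\hat\eta(P)$, and recall that $|x-y|=d+O(d^3)$. We find that $K$ is supported in $d\le\eps$, and:
\begin{equation}\label{K}
K1=1,\qquad |K(x,y)-\eta_\eps(|x-y|)|\le C\eps^{2-m}\one_{\{d\le2\eps\}}.
\end{equation}

In the rest of this section $a<1$, so that $\Lambda\kappa\to0$. Let $\F$ denote the class of even smooth functions supported in $[-2\Lambda,2\Lambda]$ which satisfy, with $C_0$ independent of $j$:
\[
|F^{(j)}(s)|\le C_j\Lambda^{C_0}\big(|s-k|+N^{-1}\big)^{-1-j}\qquad\text{for all } s\ge0,\ j\ge0.
\]

\begin{lemma}\label{lem:kernel}
Let $F\in\F$.
\begin{itemize}[leftmargin=2em]
\item[(i)] For $d\le C\Lambda\eps$ we have $F(P)(x,y)=\eps^{-m}\check F(d/\eps)+O_*(\eps^{1-m})$.
\item[(ii)] For $d\ge\eps$ we have $F(P)(x,y)=\eps^{-m}\sum_\pm\alpha_\pm(x,y)e^{\pm ikd/\eps}+O_*(1)$, where $\alpha_\pm$ are supported in $d\le2\Lambda\kappa$ and $|\nabla^j\alpha_\pm|\lesssim d^{-j}(d/\eps)^{-(m-1)/2}$ for each $j$.
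\end{itemize}
In particular, $|F(P)(x,y)|\lesssim\eps^{-m}(1+d/\eps)^{-(m-1)/2}$ for all $x,y$.
\end{lemma}

\begin{proof}
{\bf 1.} Integration by parts shows that $\hat F(t)$ and its derivatives are negligible, and decay rapidly, for $|t|\ge\Lambda N/2$. Up to negligible errors, therefore, \eqref{had} applies to $F$, and the kernel vanishes for $d\ge\Lambda\kappa$. The remainder in \eqref{had} is $\lesssim1+N\eps^2\lesssim1$. Moreover $N^{-\nu}\mathcal D^\nu F\in\F$, so the $\nu$-th term carries the factor $(\eps^2N)^\nu\le\eps^\nu$. Since $|\check F|\lesssim1$ on $\F$, (i) follows.

{\bf 2.} For (ii) it suffices to treat $\check F(r)$ with $r\ge1$. Split $F$ into a part $F_1$ supported in $||s|-k|\le k/2$ and a part vanishing near $\pm k$. The transform of the second part decays rapidly together with its derivatives, so it can be absorbed into $\alpha_+$. The Fourier transform of the sphere has the form $\sum_\pm e^{\pm ir}\omega_\pm(r)$, with symbols $\omega_\pm$ of order $-\frac{m-1}2$. Hence:
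\[
\check F_1(r)=\sum_\pm e^{\pm ikr}\int_0^\infty F_1(s)s^{m-1}\omega_\pm(rs)e^{\pm ir(s-k)}\dd s.
\]
Decompose the integrals dyadically in $|s-k|\ge1/N$, and integrate by parts where $r|s-k|>1$. This bounds their $j$-th derivatives in $r$ by $O_*(r^{-j-(m-1)/2})$.
\end{proof}

\subsection{A bilinear estimate}

Without a restriction on frequencies, the factor $q^{-1}+N^{1/2}$ below would be $N$. The gain is what makes the comparison with the free model possible.

\begin{lemma}\label{lem:bilinear}
Let $1/N\le q\le1$, and let $V\in L^2(\M)$ be real, with $\one_{[0,q]}(P)V=0$. Viewing $V$ as a multiplication operator, we have:
\[
\|R^{1/2}VR^{1/2}\|_{HS}^2\lesssim\eps^{-m}\big(q^{-1}+N^{1/2}\big)\|V\|^2.
\]
\end{lemma}

\begin{proof}
The function $F(s)=((s^2-k^2)^2+N^{-2})^{-1/2}\theta(s/2)$ belongs to $\F$, and $R\le F(P)$. So the left hand side is at most $\iint V(x)V(y)F(P)(x,y)^2$. By the Schur test, the region $d\le2\eps$ and the remainder in Lemma \ref{lem:kernel} (ii) contribute $O_*(\eps^{-m})\|V\|^2$. What is left is a sum, over dyadic $1\le r\lesssim N$, of kernels:
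\[
\eps^{-2m}r^{1-m}\alpha(x,y)e^{ilkd/\eps},\qquad l\in\{0,\pm2\},
\]
where $\alpha$ is supported in $d\asymp r\eps$ and $|\nabla^j\alpha|\lesssim(r\eps)^{-j}$.

For $l=0$, write $V=\eps\operatorname{div}U$ with $\|U\|\le\|V\|/q$. One integration by parts and the Schur test bound the contribution by $O_*(\eps^{-m}q^{-1})\|V\|^2$.

For $l=\pm2$, localize to balls of radius $cr\eps$ and rescale them to unit size. The phase becomes $r$ times a distance function that is close to the Euclidean one, and whose mixed Hessian has rank $m-1$. The $L^2$ bound for oscillatory integral operators \cite[Chapter IX, \S1]{Stein}, applied with one variable frozen on each side, gains the factor $r^{-(m-1)/2}$. The contribution is thus $O_*(\eps^{-m}r^{(3-m)/2})\|V\|^2\lesssim\eps^{-m}N^{1/2}\|V\|^2$.
\end{proof}

\section{A Helmholtz equation with linear noise}\label{sec:helm}

Here $a>0$ is arbitrary. For a measure $\varphi$ on $\M$ define:
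\[
\W[\varphi]v\doteq(K\varphi)\,v-K(\varphi v),\qquad\text{so that}\qquad
\W_xv(y)\doteq\W[\delta_x]v(y)=K(y,x)\big(v(y)-v(x)\big).
\]
The quotient $(s^2-k^2)/(\hat\eta(k)-\hat\eta(s))$ is a smooth, even, positive symbol of order $2$. Let $\beta(s)$ be its product with $\theta(s)$. With $\zeta=\mu_n-\mu$, we introduce the following operators on $\V$:
\begin{equation}\label{Y}
A[\varphi]\doteq\beta(P)\W[\varphi]\theta(P),\qquad A_x\doteq A[\delta_x],\qquad Y\doteq P^2-k^2+A[\zeta].
\end{equation}

\begin{lemma}\label{lem:ext}
Let $g$ be a bounded function. With overwhelming probability:
\begin{equation}\label{quad}
\Big|\int gv^2\dd\zeta\Big|\lesssim N^{-1/2}\|v\|^2\qquad\text{for all real } v\in\V,
\end{equation}
and the following holds for every eigenvector $f$ in the band. We have $\|\nabla u_f\|_\infty\le C\eps^{-1}\|f\|_\infty$. The function $v=\Pi u_f$ differs from $u_f$ negligibly in $L^\infty$, and $\|v\|=1+O_*(N^{-1/2})$. If $E\in I$ and $|E-\eps^2\lambda|\le\eps^2$, then $\|Yv\|\lesssim\eps^2$.
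\end{lemma}

\begin{proof}
{\bf 1.} The matrices $\frac1ng(x_i)\,\Pi\delta_{x_i}\otimes\Pi\delta_{x_i}$ have norms $\lesssim1/N$ and total variance $\lesssim1/N$. So \eqref{quad} follows from the matrix Bernstein inequality \cite{Tropp}. The scalar Bernstein inequality on a fine net gives $\mu_n(B(x,2\eps))\le C\eps^m$ and $\Deg(x)=1+o(1)$ for all $x$. The denominator in \eqref{ext} is then bounded below, and $u=u_f$ satisfies:
\[
|(\eps\nabla)^ju(x)|\le C_j\eps^{-m}\int_{B(x,2\eps)}|f|\dd\mu_n.
\]
This gives the gradient bound. By the Schur test it also gives $\|P^{2j}u\|\le C_j$ for all $j$. Hence $(1-\theta)u$ and $(1-\Pi)u$ are negligible in $L^\infty$. The estimate of $\|v\|$ is \eqref{quad} with $g=1$.

{\bf 2.} Since $u=f$ on $\X_n$, formula \eqref{ext} says that for all $x\in\M$:
\[
\int\eta_\eps(|x-y|)\big(u(x)-u(y)\big)\dd\mu_n(y)=\eps^2\lambda\,u(x).
\]
By \eqref{K}, replacing the kernel by $K$ and $\eps^2\lambda$ by $E$ produces an error $O(\eps^2)$ in $L^2(\M)$. Writing $\mu_n=\mu+\zeta$, we arrive at $(\hat\eta(k)-K)u+\W[\zeta]u=O(\eps^2)$. Now apply $\beta(P)$.
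\end{proof}

\begin{remark}\label{rem:count}
By \eqref{quad}, the restriction map $\Phi:\V\to L^2(\mu_n)$ is an almost isometry. By \eqref{K}, $\eps^2\GL=1-\Phi K\Phi^*+o(1)$ in operator norm. Weyl's law then shows that the band contains $(C_I+o(1))\eps^{-m}$ eigenvalues, where $C_I>0$ if $I$ has positive length.
\end{remark}

For an operator $T\ge0$, let $\varpi[T]$ denote multiplication by the function $y\mapsto\sup_{d_\M(y,z)\le\eps}T(z,z)$.

\begin{lemma}\label{lem:cov}
For every $T\ge0$ on $\V$:
\[
\int A_x^*TA_x\dd x\le C\,\theta\,\varpi[\beta T\beta]\,\theta,\qquad
\int A_xTA_x^*\dd x\le C\,\beta\,\varpi[\theta T\theta]\,\beta.
\]
Moreover, $\|R_\gamma^{1/2}A_xR_\gamma^{1/2}\|\lesssim\eps^{-m}$ for $\eps\le\gamma\le1$.
\end{lemma}

\begin{proof}
We have $\W_xv=\int K(y,x)(v(y)-v(x))\delta_y\dd y$ and $\W_x^*v=\int K(y,x)v(y)(\delta_y-\delta_x)\dd y$. Also $\|T^{1/2}\beta\delta_y\|^2=(\beta T\beta)(y,y)$, and likewise for $\theta$. Use the triangle inequality, then the Cauchy--Schwarz inequality with $\int|K(y,x)|\dd y\le C$, and integrate in $x$. This proves the first two bounds. The last one follows from the same representation and \eqref{weyl}.
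\end{proof}

By Lemma \ref{lem:cov} and \eqref{weyl}, the matrix $R_\gamma^{1/2}A[\zeta]R_\gamma^{1/2}$ is a sum of independent centered terms with norms $\lesssim1/N$ and total variance $\lesssim1/(N\gamma)$. So, with overwhelming probability:
\begin{equation}\label{bern}
\|R_\gamma^{1/2}A[\zeta]R_\gamma^{1/2}\|\lesssim(N\gamma)^{-1/2}.
\end{equation}
Put $\gamma_1\doteq\max\{\eps,\Lambda^{C_1}/N\}$, with $C_1$ so large that for $\gamma=\gamma_1$ the right hand side of \eqref{bern}, including its implicit factor, is at most $\frac14$.

\begin{lemma}\label{lem:apriori}
On this event, if $v\in\V$ satisfies $\|R_{\gamma_1}^{1/2}Yv\|\le\frac14\|R_{\gamma_1}^{-1/2}v\|$, then $\|R_{\gamma_1}^{-1/2}v\|\le2\gamma_1^{1/2}\|v\|$. In particular, if $a<1$:
\begin{equation}\label{apriori}
\|Yv\|_-\le\tfrac14\|v\|_+\quad\Longrightarrow\quad\|v\|_+\lesssim N^{-1/2}\|v\|.
\end{equation}
\end{lemma}

\begin{proof}
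With $\gamma=\gamma_1$ we have:
\[
\|R_\gamma^{-1/2}v\|\le\|R_\gamma^{1/2}(P^2-k^2)v\|+\gamma\|R_\gamma^{1/2}v\|\le\tfrac12\|R_\gamma^{-1/2}v\|+\gamma^{1/2}\|v\|.
\]
For \eqref{apriori}, note that $R_{\gamma_1}\le R$.
\end{proof}

\bigskip
\begin{center}{\bf\large PART 2}\end{center}

\section{The free model and the transfer principle}\label{sec:free}

In Part 2 we assume that $a<1$. Let $\{e_j\}_{j\ge0}$ be a real orthonormal basis of eigenfunctions of $\Delta$, with $e_0=1$. The coefficients $\int e_j\dd\zeta$ with $j\ge1$ are centered and uncorrelated, with variance $1/n$. The free model replaces them by free semicircular variables.

Let $\Fock$ be the full Fock space over $\ell^2(\mathbb N)$. Its creation operators $\ell_j$ satisfy $\ell_i^*\ell_j=\delta_{ij}$. On $\V\otimes\Fock$ define:
\[
\bL\doteq n^{-1/2}\sum_{j\ge0}A[e_j]\otimes\ell_j,\qquad
\bD\doteq n^{-1/2}\sum_{j\ge0}A[e_j]\otimes\ell_j^*,\qquad
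\bY\doteq P^2-k^2+\bL+\bD.
\]
An operator $T$ on $L^2(\M)$ is identified with $T\otimes1$. Parseval's identity gives:
\begin{equation}\label{contr}
\bD T\bL=\frac1n\int A_xTA_x\dd x,\quad
\bL^*T\bL=\frac1n\int A_x^*TA_x\dd x,\quad
\bD T\bD^*=\frac1n\int A_xTA_x^*\dd x.
\end{equation}
Hence, by Lemma \ref{lem:cov} and \eqref{weyl}, for $\eps\le\gamma\le1$:
\begin{equation}\label{LD}
\|R_\gamma^{1/2}\bL\|+\|\bD R_\gamma^{1/2}\|\lesssim N^{-1/2},\qquad \|\bD R_\gamma\|\lesssim(N\gamma)^{-1/2}.
\end{equation}
In particular \eqref{bern} holds with $\bL+\bD$ in place of $A[\zeta]$. So \eqref{apriori} holds for $\bY$ too.

We quote the combination of the spectral inclusion theorem of \cite[Section 2]{BBvH} with the universality theorem of \cite[Section 2]{BvH}.

\begin{theorem}[\cite{BBvH,BvH}]\label{thm:cited}
Let $X=X_0+\sum_iZ_i$ be a Hermitian random matrix of size $D$, where $X_0$ is deterministic and the $Z_i$ are independent, centered and Hermitian, with $\|Z_i\|\le\varrho$. Put:
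\[
\sigma^2=\Big\|\sum_i\E Z_i^2\Big\|,\qquad \upsilon^2=\sup_{\|B\|_{HS}\le1}\sum_i\E|\tr(BZ_i)|^2.
\]
Let $X_j$ be Hermitian matrices such that $X_0+\sum_{j\geq 1}g_jX_j$, with independent standard Gaussians $g_j$, has the covariance of $X$. Let $X_{\rm free}=X_0\otimes1+\sum_{j\geq 1}X_j\otimes(\ell_j+\ell_j^*)$. Then, for $s\ge1+\log D$, with probability at least $1-2De^{-s}$:
\[
\spec(X)\subset\spec(X_{\rm free})+Cs\big((\sigma\upsilon)^{1/2}+\varrho^{1/3}\sigma^{2/3}+\varrho\big)[-1,1],
\]
where $C$ is a universal constant.
\end{theorem}

\begin{proposition}[Transfer]\label{prop:transfer}
There is $t_0=\Lambda^{C}N^{-1/10}$ with the following property. Let $t_0\le t\le1$ and $\alpha\ge0$. Let $Q$ be a deterministic Hermitian operator on $\V$ with $|\langle v,Qv\rangle|\le\|v\|_+^2$. Assume that for all $\psi\in\V\otimes\Fock$:
\[
\|\bY\psi\|_-\le t\|\psi\|_+\quad\Longrightarrow\quad\langle\psi,Q\psi\rangle\le\alpha\|\psi\|_+^2.
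\]
Then, with overwhelming probability, uniformly in $Q$, $t$, $\alpha$, we have for all $v\in\V$:
\[
\|Yv\|_-\le t_0\|v\|_+\quad\Longrightarrow\quad\langle v,Qv\rangle\le\Big(\alpha+\frac{9t_0}{t}\Big)\|v\|_+^2.
\]
\end{proposition}

\begin{proof}
Write $\widehat T=R^{1/2}TR^{1/2}$. Let $q=N^{-3/5}$ and $\Pi_q=\one_{[0,q]}(P)$, so that $\Pi_q(x,x)\le C(q/\eps)^m$.

{\bf 1.} We first remove the low frequencies of the noise. Bernstein's inequality on a fine net gives $\|\Pi_q\zeta\|_\infty\lesssim(q^m/N)^{1/2}$ with overwhelming probability. Since $\|A[\varphi]\|\lesssim\|\varphi\|_\infty$, $\|R\|\le N$ and $m\ge2$, we get:
\[
\|\widehat A[\Pi_q\zeta]\|\lesssim N^{1/2}q=N^{-1/10}.
\]
The terms of $\widehat\bL+\widehat\bD$ with $e_j$ in the range of $\Pi_q$ obey the same bound. Indeed, over these $j$, both $\sum A[e_j]^*A[e_j]$ and $\sum A[e_j]A[e_j]^*$ have norm $\lesssim\sup_x\sum e_j(x)^2\le C(q/\eps)^m$.

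{\bf 2.} The rest of the noise is the sum of the independent centered matrices $\frac1n\widehat A[(1-\Pi_q)\delta_{x_i}]$. We estimate the parameters of Theorem \ref{thm:cited} for their Hermitian dilations. Lemma \ref{lem:cov} gives $\sigma\lesssim1$ and $\varrho\lesssim N^{-1}+q^m\lesssim N^{-1}$. Next, $K$ commutes with $\Pi_q$ and with $R$, so Lemma \ref{lem:bilinear} applies to both terms of $\W[V]$. It yields:
\[
\upsilon^2\le\frac Cn\sup\big\{\|\widehat A[V]\|_{HS}^2;\ \|V\|=1,\ \Pi_qV=0\big\}\lesssim\frac{q^{-1}+N^{1/2}}{N}\lesssim N^{-2/5}.
\]
Take $s=\Lambda$ in Theorem \ref{thm:cited}, and restore the low frequencies on both sides using step 1. We conclude that for a suitable $t_0=\Lambda^CN^{-1/10}$ and any deterministic $T$ on $\V$, with overwhelming probability:
\begin{equation}\label{incl}
\text{the singular values of }\begin{pmatrix}\widehat Y\\T\end{pmatrix}
\text{ lie within $t_0$ of }\ \{0\}\cup\spec\left|\begin{pmatrix}\widehat\bY\\T\end{pmatrix}\right|.
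\end{equation}

{\bf 3.} Let $s_0=t\sqrt{(1-\alpha)_+}$. If $s_0\le3t_0$, the conclusion is trivial, since $\|\widehat Q\|\le1$. Otherwise put $T_r=t(1-\widehat Q)^{1/2}+r$ for $r\ge0$. The hypothesis gives:
\[
\|\widehat\bY\psi\|^2+\|T_r\psi\|^2\ge s_0^2\|\psi\|^2\qquad\text{for all }\psi,
\]
as one sees by treating the cases $\|\widehat\bY\psi\|\le t\|\psi\|$ and $\|\widehat\bY\psi\|>t\|\psi\|$ separately.

Let $s(r)$ be the least singular value in \eqref{incl} for $T=T_r$. With overwhelming probability, $s(r)\notin(t_0,s_0-t_0)$ for all multiples $r\le2$ of $t_0$. This interval is longer than $t_0$, the function $s$ is $1$-Lipschitz, and $s(r)\ge1$ for $r\ge1$. Therefore $s(0)\ge s_0-t_0$. For a unit vector $w$ with $\|\widehat Yw\|\le t_0$, this reads:
\[
t_0^2+t^2\big(1-\langle w,\widehat Qw\rangle\big)\ge t^2(1-\alpha)-2tt_0.
\]
Taking $w=R^{-1/2}v/\|v\|_+$ finishes the proof.
\end{proof}

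\section{The collision operator}\label{sec:coll}

In $\R^m$, the operator $\W[e^{i(\xi-\xi')\cdot x/\eps}]$ maps $e^{i\xi'\cdot x/\eps}$ to $\ff(\xi,\xi')e^{i\xi\cdot x/\eps}$, where:
\[
\ff(\xi,\xi')\doteq\hat\eta(|\xi-\xi'|)-\hat\eta(|\xi|).
\]
Define the self-energy by the following integral, for any $\xi\in\R^m$ with $|\xi|=k$:
\[
\Sigma\doteq\frac{\beta(k)}{N(2\pi)^m}\int_{\R^m}\frac{\ff(\xi,\xi')\ff(\xi',\xi)\,(\theta\beta)(|\xi'|)}{|\xi'|^2-k^2-i0}\dd\xi'.
\]
Since $\ff(\xi',\xi)$ decays rapidly in $\xi'$, we have $|\Sigma|\le C/N$. On the shell $\ff$ is symmetric, and so:
\begin{equation}\label{Gamma}
\Gamma\doteq\Im\Sigma=\frac{\pi k^{m-2}\beta(k)^2}{2N(2\pi)^m}\int_{S^{m-1}}\ff(k\vartheta,k\vartheta')^2\dd\vartheta'\asymp\frac1N.
\end{equation}
For the lower bound, note that $\ff(\xi,\xi)=E$ on the shell. We put:
\[
M=M_+\doteq(P^2-k^2-\Sigma)^{-1},\qquad M_-\doteq M^*.
\]
Then $|M|\asymp R$ on $\V$, and $\Im M=\Gamma MM^*$. As functions of $P$, both $\theta M$ and $\beta M$ belong to $\F$.

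The collision operator acts on functions on $S^*\M$ by:
\[
\Cc b(x,\vartheta)\doteq\frac{\int\ff(k\vartheta,k\vartheta')^2\,b(x,\vartheta')\dd\vartheta'}{\int\ff(k\vartheta,k\vartheta')^2\dd\vartheta'}.
\]
On each fiber it is a rotation invariant Markov operator. Its kernel is real analytic and not identically zero, hence positive almost everywhere. So it multiplies spherical harmonics of degree $j\ge1$ by a number $c_j\le1-c$, uniformly in $j$ and $E$. In particular $1-\Cc$ is invertible on the smooth functions with $\bar b=0$.

\begin{lemma}\label{lem:coll}
Let $b\in C^\infty(S^*\M)$ and $B=\Op(b)$. Then:
\begin{itemize}[leftmargin=2.3em]
\item[(i)] $\chi(\bD M\bL-\Sigma)=O_*(N^{-3/2})$ and $\chi(\bD M^*\bL-\bar\Sigma)=O_*(N^{-3/2})$;
\item[(ii)] $\chi\bD MM^*\bD^*\chi=\chi+O_*(N^{-1/2})$;
\item[(iii)] $\chi\bD M_\pm\big(B\pm\frac{i}{2\Gamma}[P^2,B]\big)M_\mp\bD^*\chi=\chi\Op(\Cc b)\chi+O_*(N^{-1/2})$;
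\item[(iv)] $\bD MBM\bD^*=O_*(\kappa+N^{-1})$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf 1.} Let $T$ have a continuous kernel. The kernels of $\int\W_xT\W_x\dd x$ and $\int\W_xT\W_x^*\dd x$ at $(z,z')$ are, respectively:
\begin{equation}\label{kern}
\begin{gathered}
\int K(z',y)\Big[K(z,y)\big(T(z,z')-T(y,z')\big)-K(z,z')\big(T(z,y)-T(z',y)\big)\Big]\dd y,\\
\int K(z,y)K(z',y)\Big[T(z,z')-T(z,y)-T(y,z')+T(y,y)\Big]\dd y.
\end{gathered}
\end{equation}
They vanish unless $d_\M(z,z')\le2\eps$, and they involve $T$ only on $B(z,2\eps)$. Say that $T$ has \emph{local symbol} $p$ if, in normal coordinates at each $z$ and for $y,y'\in B(z,2\eps)$:
\[
T(y,y')=(2\pi\eps)^{-m}\int e^{i\xi'\cdot(y-y')/\eps}p(z,\xi')\dd\xi'+O_*(\eps^{1-m}).
\]
Let $F\in\F$. By Lemma \ref{lem:kernel} (i), $F(P)$ has local symbol $F(|\xi'|)$. By the decay of the kernel of $B$, both $F(P)B$ and $BF(P)$ have local symbol $F(|\xi'|)b$.

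For such $T$, replace every ingredient of \eqref{kern} by its Euclidean version in normal coordinates at $z$. The resulting error is $O_*(\eps^{1-2m})$. The Euclidean expressions are computed by the Fourier transform. The Schur test then gives:
\begin{equation}\label{flat}
\begin{aligned}
\eps^m\!\int\W_xT\W_x\dd x&=\Op\Big((2\pi)^{-m}\!\int\ff(\xi,\xi')\ff(\xi',\xi)\,p\dd\xi'\Big)+O_*(\eps),\\
\eps^m\!\int\W_xT\W_x^*\dd x&=\Op\Big((2\pi)^{-m}\!\int\ff(\xi,\xi')^2\,p\dd\xi'\Big)+O_*(\eps).
\end{aligned}
\end{equation}
The symbols on the right have seminorms $\lesssim1$.

{\bf 2.} For (i), combine \eqref{contr} with the first line of \eqref{flat} for $T=\theta M\beta$. Replacing $M$ by $(|\xi'|^2-k^2-i0)^{-1}$ changes the symbol by $O_*(1/N)$, because the rest of the integrand is smooth. Now use \eqref{shell} and $\chi\beta(P)=\beta(k)\chi+O(N^{-1/2})$. The second estimate in (i) is the complex conjugate of the first.

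{\bf 3.} The resolvent identity gives:
\[
M_\pm\Big(B\pm\frac i{2\Gamma}[P^2,B]\Big)M_\mp=\pm\frac{M_\pm B-BM_\mp}{2i\Gamma}.
\]
After multiplication by $\Gamma$ and by $\theta$ on both sides, the right hand side has local symbol $b\,\Im M$. Up to $O_*(1/N)$, integration against $\Im M$ is integration against $\pi\delta(|\xi'|^2-k^2)$. So (iii) follows from the second line of \eqref{flat}, together with \eqref{shell} and \eqref{Gamma}. The same argument with the identity in place of $B$ proves (ii).

{\bf 4.} For (iv), write $MBM=M^2B+M^2[P^2,B]M$. By \eqref{LD}, $\|\bD M\|+\|M\bD^*\|\lesssim1$. So the second term contributes $O_*(N\eps)=O_*(\kappa)$. As for the first term, $F=\theta M^2$ satisfies $F/N\in\F$. Since $M^2=\mathcal DM$, an integration by parts near $s=k$ gives $|\check F(r)|\lesssim1$ for $r\le C\Lambda$. By Lemma \ref{lem:kernel} (i), the kernel of $\theta M^2B\theta$ is then $O_*(\eps^{-m})$ for $d\le2\eps$. By \eqref{kern}, this term contributes $O_*(1/N)$.
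\end{proof}

\section{Outgoing and incoming waves}\label{sec:waves}

A vector $\psi\in\V\otimes\Fock$ is a function on $\M$ with values in $\Fock$. We write $|\psi(x)|$ for the norm of its value at $x$.

\begin{proposition}\label{prop:free}
Let $N^{-1/4}\le t\le\frac14$, and let $\psi\in\V\otimes\Fock$ satisfy $\|\psi\|=1$ and $\|\bY\psi\|_-\le t\|\psi\|_+$. Let $b\in C^\infty(S^*\M)$. Then:
\begin{itemize}[leftmargin=2.3em]
\item[(i)] $|\langle\psi,\Op(b)\psi\rangle|\lesssim\kappa+t^{1/2}$, if $\bar b=0$;
\item[(ii)] $|\langle\psi,\Op(b)\psi\rangle|\lesssim\kappa+t^{1/2}\kappa^{-2}$, if $\int_\M\bar b=0$;
\item[(iii)] $\eps^m|\psi(x)|^2\lesssim t/N$ for all $x\in\M$.
\end{itemize}
\end{proposition}

\begin{proof}
{\bf 1.} By \eqref{apriori} for $\bY$, we have $\|\psi\|_+\lesssim N^{-1/2}$ and $\|\bY\psi\|_-\lesssim tN^{-1/2}$. Hence $\|(1-\chi)\psi\|\lesssim N^{-1/4}$. Define:
\[
\phi_+\doteq N(\bD+\Sigma)\psi,\qquad\phi_-\doteq N(\bD+\bar\Sigma)\psi,\qquad\varphi_\pm\doteq\chi\phi_\pm.
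\]
By \eqref{LD}, $\|\phi_\pm\|\lesssim1$. Directly from the definitions:
\begin{equation}\label{split}
\varphi_+-\varphi_-=2iN\Gamma\,\chi\psi,\qquad \bY\psi=M_\pm^{-1}\psi+\bL\psi+N^{-1}\phi_\pm.
\end{equation}
Applying $N\bD M$ to the second identity, we obtain:
\[
\phi_++\bD M\phi_+=N\bD M\bY\psi-N(\bD M\bL-\Sigma)\psi,
\]
and similarly for $\phi_-$. The first term on the right is $O_*(t)$, by \eqref{LD}. After projecting with $\chi$, the second is $O_*(N^{-1/2})$, by Lemma \ref{lem:coll} (i). Also $\|\bD M_\pm(1-\chi)\|\lesssim N^{-1/4}$, by \eqref{LD} with $\gamma=N^{-1/2}$. Thus:
\[
\|\varphi_\pm+U_\pm^*\varphi_\pm\|\lesssim t,\qquad\text{where }U_\pm\doteq M_\mp\bD^*\chi.
\]
By Lemma \ref{lem:coll} (ii), $U_\pm$ is almost an isometry on the range of $\chi$. From the identity:
\[
\|\varphi+U\varphi\|^2=2\Re\langle\varphi+U^*\varphi,\varphi\rangle+\|U\varphi\|^2-\|\varphi\|^2,
\]
we conclude that:
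\begin{equation}\label{fixed}
\|\varphi_\pm+U_\pm\varphi_\pm\|\lesssim t^{1/2}.
\end{equation}

{\bf 2.} We derive the Boltzmann equation. Let $\gX$ be the geodesic vector field on $S^*\M$, and put $l=k\eps/\Gamma\asymp\kappa$. Define $W_\pm(b)=\langle\varphi_\pm,\Op(b)\varphi_\pm\rangle$. By \eqref{fixed}, for every operator $T$ with $\|T\|\le C$:
\[
\langle\varphi_\pm,T\varphi_\pm\rangle=\langle\varphi_\pm,U_\pm^*TU_\pm\varphi_\pm\rangle+O_*(t^{1/2}).
\]
Take $T=B\pm\frac i{2\Gamma}[P^2,B]$ with $B=\Op(b)$. On the shell $\{|\xi|^2,b\}=2k\gX b$, so by \eqref{calc} and \eqref{shell} the left hand side is $W_\pm(b\pm l\gX b)+O_*(N^{-1/2})$. The right hand side is evaluated by Lemma \ref{lem:coll} (iii). We find that for every smooth $b$:
\begin{equation}\label{boltz}
W_\pm\big((1-\Cc)b\big)\pm l\,W_\pm(\gX b)=O_*(t^{1/2}).
\end{equation}

{\bf 3.} If $\bar b=0$, we apply \eqref{boltz} to $(1-\Cc)^{-1}b$ and get:
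\begin{equation}\label{Wiso}
|W_\pm(b)|\lesssim\kappa+t^{1/2}.
\end{equation}
Next let $h\in C^\infty(\M)$. Since $\Cc h=h$, \eqref{boltz} gives $|W_\pm(\gX h)|\lesssim t^{1/2}\kappa^{-1}$. The function $\gX h$ is a spherical harmonic of degree one on each fiber, so $(1-\Cc)\gX h=(1-c_1)\gX h$. A second use of \eqref{boltz} gives $|W_\pm(\gX^2h)|\lesssim t^{1/2}\kappa^{-2}$. The fiber average of $\gX^2h$ is $\Delta h/m$. If $\int_\M\bar b=0$, we solve $\Delta h=m\bar b$ and apply \eqref{Wiso} to $b-\gX^2h$. The result is:
\begin{equation}\label{Wque}
|W_\pm(b)|\lesssim\kappa+t^{1/2}\kappa^{-2}.
\end{equation}

{\bf 4.} The two waves do not interfere. Indeed, by \eqref{fixed} and Lemma \ref{lem:coll} (iv):
\[
\langle\varphi_+,B\varphi_-\rangle=\langle\varphi_+,\bD MBM\bD^*\varphi_-\rangle+O_*(t^{1/2})=O_*(\kappa+t^{1/2}).
\]
The other cross term is the same up to conjugation and $O_*(\eps)$. Since $N\Gamma\asymp1$, claims (i) and (ii) now follow from \eqref{split}, \eqref{Wiso} and \eqref{Wque}.

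{\bf 5.} To prove (iii), we use \eqref{split} to write:
\begin{equation}\label{five}
\psi=M\bY\psi-\frac1NM(1-\chi)\phi_+-\frac1NM(\varphi_++U_+\varphi_+)-M\bL\psi+\frac1NMU_+\varphi_+.
\end{equation}
For an operator $G$ on $\V$ we have $|G\psi'(x)|^2\le(GG^*)(x,x)\|\psi'\|^2$. By \eqref{weyl} and \eqref{fixed}, the first three terms of \eqref{five} contribute to $\eps^m|\psi(x)|^2$ at most $O_*(t^2/N)$, $O_*(N^{-3/2})$ and $O_*(t/N)$, respectively.

For the last two terms, let $w(y)=(1+d_\M(x,y)/\eps)^{1-m}$. Use \eqref{contr} and Lemma \ref{lem:cov}, with $T$ the rank one operators generated by $\Pi M^*\delta_x$ and by $\Pi MM^*\delta_x$. Lemma \ref{lem:kernel} applies to $\beta M^*$ and to $\theta MM^*/N$, and yields:
\[
\eps^m|M\bL\psi(x)|^2\lesssim\frac1N\int w\,|\theta\psi|^2,\qquad
\frac{\eps^m}{N^2}|MU_+\varphi_+(x)|^2\lesssim\frac1N\int w\,|\beta\varphi_+|^2.
\]
By \eqref{weyl}, both $\psi'=\theta\psi$ and $\psi'=\beta\varphi_+$ satisfy $\|\psi'\|\lesssim1$ and $\eps^m\sup|\psi'|^2\lesssim N^{-1/2}$. Splitting the integrals at distance $r\eps$ from $x$, with $r=N^{1/4}$, we get:
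\[
\int w\,|\psi'|^2\le r^{-1}\|\psi'\|^2+Cr\eps^m\sup|\psi'|^2\lesssim N^{-1/4}\le t.
\]
This proves (iii).
\end{proof}

\bigskip
\begin{center}{\bf\large PART 3}\end{center}

\section{Proofs of the main theorems}\label{sec:proofs}

Fix an $\eps^2$-net of $I$. By the union bound, we may assume that the events of sections \ref{sec:helm} and \ref{sec:free} hold for all $E$ in the net. Given an eigenvector $f$ in the band, let $E$ be a point of the net nearest to $\eps^2\lambda$, and let $v=\Pi u_f$. Then $\|Yv\|\lesssim\eps^2$ by Lemma \ref{lem:ext}, so Lemma \ref{lem:apriori} applies to $v$. When $a<1$, this gives:
\begin{equation}\label{ready}
\|Yv\|_-\le t_0\|v\|_+,\qquad\|v\|_+\lesssim N^{-1/2}.
\end{equation}
In each proof, the factors $\Lambda^{C_0}$ are absorbed at the end by choosing $\tau$ small.

\medskip
\noindent{\bf A proof of Theorems \ref{thm:QUE} and \ref{thm:iso}.}
By \eqref{ready}, $\|(1-\chi_0(P))v\|\lesssim N^{-1/2}$. Together with \eqref{quad}, this gives for $g\in C^\infty(\M)$:
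\begin{equation}\label{pos}
\langle v,\Op(g)v\rangle=\frac1n\sum_{i=1}^ng(x_i)f(x_i)^2+O_*(N^{-1/2}).
\end{equation}
Apply Proposition \ref{prop:transfer} to $Q=\pm(CN)^{-1}\Pi(\Re\Op(b))\Pi$. Its hypothesis is supplied by Proposition \ref{prop:free}, since $\|\psi\|^2\le N\|\psi\|_+^2$. In view of \eqref{ready}, for any fixed choice of $t\in[t_0,\frac14]$ we obtain:
\[
|\langle v,\Op(b)v\rangle|\lesssim\kappa+\frac{N^{-1/10}}{t}+
\begin{cases}t^{1/2}&\text{if }\bar b=0,\\ t^{1/2}\kappa^{-2}&\text{if }\int_\M\bar b=0.\end{cases}
\]
In the first case take $t=N^{-1/15}$. The bound becomes $\eps^{1-a}+\eps^{a/30}$. Applied to $b-\bar b$, together with \eqref{pos}, it proves Theorem \ref{thm:iso}.

In the second case take $t=(N^{-1/10}\kappa^2)^{2/3}$. If $a>\frac{40}{41}$, then $t\ge t_0$ for small $\tau$. The bound becomes:
\[
\kappa+N^{-1/30}\kappa^{-4/3}=\eps^{1-a}+\eps^{(41a-40)/30}.
\]
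Applied to $b-\int_\M\bar b$ and to $g-\int_\M g$, together with \eqref{pos}, it proves Theorem \ref{thm:QUE}. \qed

\medskip
\noindent{\bf A proof of Theorem \ref{thm:sup}.}
If $a\ge1$, then $\gamma_1\lesssim\eps$. By \eqref{weyl} and Lemma \ref{lem:apriori}:
\[
|v(x)|^2\le R_{\gamma_1}(x,x)\,\|R_{\gamma_1}^{-1/2}v\|^2\lesssim\eps^{1-m}.
\]
If $a<1$, apply Proposition \ref{prop:transfer} to the form $\langle v,Qv\rangle=\Lambda^{-C}\eps^m|v(x)|^2$, which is bounded by $\|v\|_+^2$ for large $C$. Proposition \ref{prop:free} (iii) allows $\alpha=O_*(t)$. With $t=N^{-1/20}$ we get:
\[
\eps^m|v(x)|^2\lesssim\Big(t+\frac{N^{-1/10}}t\Big)\frac1N\lesssim N^{-21/20}.
\]
This holds simultaneously for all $x$ in an $\eps^m$-net of $\M$. It extends to all $x$ because $\|\nabla v\|_\infty\lesssim\eps^{-1-m/2}$. In both cases the Lipschitz estimate follows from the gradient bound of Lemma \ref{lem:ext}. \qed

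\medskip
\noindent{\bf A proof of Theorem \ref{thm:dense}.}

{\bf 1.} Now $\gamma_1=\eps$, and Lemma \ref{lem:apriori} gives $\|R_\eps^{-1/2}v\|\le C\eps^{1/2}$. By \eqref{bern}:
\[
\|R_\eps^{1/2}(P^2-k^2)v\|\lesssim\eps^{3/2}+\kappa^{-1/2}\eps^{1/2}.
\]
For $s\ge0$ we have the elementary inequality:
\[
|e^{iTs/\eps}-e^{iTk/\eps}|^2\le\frac{C_T}{\eps}\cdot\frac{(s^2-k^2)^2}{|s^2-k^2|+\eps}.
\]
Hence $\|e^{iT\sqrt{-\Delta}}v-e^{iTk/\eps}v\|\lesssim\eps+\kappa^{-1/2}$. Since $k(E)=k(\eps^2\lambda)+O(\eps^2)$, this proves (i).

{\bf 2.} Let $\M$ be a surface of revolution that contains a band around the equator of a round sphere of radius $r_1=r$, and another such band with radius $r_2=r/2$. Choose $b_j\ge0$ so that every geodesic issued from its support is a great circle inside the $j$-th band, and let $B_j=\Op(b_j)$. On a sphere of radius $r_j$, the eigenvalues of $\sqrt{-\Delta}$ are $(l+\frac12)/r_j+O(1/l)$ with $l\in\mathbb N$. So on that sphere:
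\[
e^{2\pi ir_j\sqrt{-\Delta}}B_j=-B_j+O(\eps).
\]
By Egorov's theorem, the wave $e^{is\sqrt{-\Delta}}B_jw$ is negligible outside a compact part of the band, for $|s|\le2\pi r_j$ and $\|w\|\le1$. By Duhamel's formula, the same identity therefore holds on $\M$.

Let $z=e^{i\pi rk/\eps}$. Part (i), with any admissible exponent $c'>c$, now gives:
\[
(z^2+1)\langle u_f,B_1u_f\rangle=O(\eps^{c'}),\qquad(z+1)\langle u_f,B_2u_f\rangle=O(\eps^{c'}).
\]
Since $(z^2+1)-(z-1)(z+1)=2$, one of the two prefactors has modulus at least $\frac23$. This proves (ii). \qed

\end{document}
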